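\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\kbar}{\overline k}
\newcommand{\tX}{\widetilde X}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Rea}{Re}

\title[Rationality of Fano threefolds over nonclosed fields]{Rationality criteria for smooth Fano threefolds over arbitrary fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

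\begin{document}

\begin{abstract}
Of the 105 families of smooth Fano threefolds, 88 are geometrically rational. We give a necessary and sufficient condition for every member of these 88 families to be rational over an arbitrary field of characteristic zero. This includes the cases that intermediate Jacobians and their torsors do not decide.

The criteria follow from a general theorem: the numerical Grothendieck group of a rational threefold has a semiorthogonal decomposition into pieces coming from separable algebras and \emph{untwisted} curves over the ground field. We construct this decomposition from the Stokes structure of the quantum connection.
\end{abstract}
\maketitle

\section{Introduction}

Over an algebraically closed field of characteristic zero, smooth Fano threefolds form 105 families. All members of 88 of them are rational, and the general member of each of the others is irrational (see the survey \cite{Zha}). Over a nonclosed field $k$, a member of the 88 families can be irrational even if it has a $k$-point. The intermediate Jacobian torsor (IJT) obstruction of Hassett--Tschinkel and Benoist--Wittenberg \cite{HT,BW2} accounts for this in geometric Picard rank one \cite{KP1}. Kuznetsov and Prokhorov also settled five of the six further families that have forms of Picard rank one \cite{KP2}.

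In higher Picard rank the IJT obstruction is not enough. Frei, Ji, Sankar, Viray and Vogt found irrational real double covers $Y\to\PP^1\times\PP^2$, branched in a $(2,2)$-divisor, for which it vanishes \cite{FJSVV1}. In \cite{FJSVV2} they ask whether such a $Y$ can be rational when $Y\to\PP^1$ has no section. Extending \cite{JJ}, they exclude this over $\RR$ when the discriminant quartic of $Y\to\PP^2$ is smooth and its real locus is not a single oval. Real members of the other families are studied in \cite{FM}.

In this paper we decide rationality for all 88 families over every field of characteristic zero. We use the Mori--Mukai numbering and write $G=\operatorname{Gal}(\kbar/k)$.

\begin{thm}\label{thm:main}
Let $X$ be a smooth Fano threefold over a field $k$ of characteristic zero, belonging to one of the 88 geometrically rational families. If the family appears in Table~\ref{tab:main}, then $X$ is rational if and only if $X(k)\neq\emptyset$ and the listed condition holds. Otherwise $X$ is rational if and only if $X(k)\neq\emptyset$.
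\end{thm}

\begin{table}[h]
\small
\begin{tabular}{p{2.7cm}p{5.4cm}p{6.9cm}}
Family & $X_{\kbar}$ & Condition\\ \hline
1-8, 1-9 & genus $9$, resp.\ genus $10$ & the Hilbert scheme of twisted cubics, resp.\ conics, has a $k$-point\\
1-14, 2-10, 2-16 & an intersection of two quadrics $V$, or a blow-up of $V$ & $V$ contains a line defined over $k$\\
2-12, 3-3, 3-9 & $h^{1,2}=3$ & $G$ acts trivially on $\Pic X_{\kbar}$\\
2-18, 3-2, 3-4 & a quadric surface bundle over $\PP^1$, or a blow-up of one & the quadric bundle has a section\\
4-1 & a $(1,1,1,1)$-divisor in $(\PP^1)^4$ & $G$ fixes one of the four factors\\
4-2 & a conic bundle over $\PP^1\times\PP^1$ with two disjoint negative sections & $G$ fixes both sections; or $G$ fixes both rulings and one of the two maps $X\to\PP^1$ has a section\\
7-1, \dots, 10-1 & $\PP^1\times S$ with $K_S^2\le4$ & $S$ is rational over $k$\\ \hline
\end{tabular}
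\medskip
\caption{}\label{tab:main}
\end{table}

\begin{remarks}\hfill
\begin{enumerate}
\item The first three rows follow from \cite{HT,BW1,BW2,KP1,KP2}. Our contribution is the necessity of the conditions in the last four rows.
\item For family 4-1, irrationality when $G$ permutes the factors transitively is \cite[Conjecture 1.3]{KP2}. That case is treated as an example in \cite{KKPY}, and our argument for this family is modelled on theirs.
\item Characteristic zero is essential to the proof. We say nothing about odd characteristic, which \cite{FJSVV2} allows.
\end{enumerate}
\end{remarks}

The fourth row is a case of the following result, which answers the question of \cite{FJSVV2} in characteristic zero.

\begin{thm}\label{thm:quadric}
Let $Y\to\PP^1_k$ be a quadric surface bundle with $Y$ smooth and with at least six singular geometric fibers. Then $Y$ is rational if and only if $Y\to\PP^1$ has a section.
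\end{thm}

Both theorems come from a restriction on all rational threefolds. Let $K(X)$ be the Grothendieck group of $X_{\kbar}$ modulo numerical equivalence, with its Euler form $\chi$. We call a sublattice \emph{elementary} if it is the isometric image, under a correspondence defined over $k$, of the Grothendieck group of a separable algebra or of a curve of positive genus (Definition~\ref{def:elem}). No Brauer class is allowed on the curve.

\begin{thm}\label{thm:structure}
Let $X$ be a smooth projective threefold that is rational over $k$. Then $K(X)$ has a semiorthogonal decomposition into elementary lattices whose genera add up to $h^{1,2}(X)$. In particular, $K(X)$ is a permutation $G$-module.
\end{thm}

This is the numerical form of a prediction about derived categories due to Kuznetsov and Bernardara--Bolognesi \cite{Kuz2,BB}; we do not prove the categorical form. The blow-up formula alone gives such a decomposition only after adding further pieces, and the difficulty is to cancel them. We do so by showing that the decomposition can be read off from the quantum connection (Theorem~\ref{thm:blocks}).

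The idea of following the spectrum of quantum multiplication through a weak factorization is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, and rests on Iritani's formal decomposition for blow-ups \cite{Iri1}. It has since been applied to conic bundles \cite{CKPZ} and to integral Hodge structures of fourfolds \cite{Gue}. A formal decomposition with complex coefficients does not see Brauer classes, so we need its compatibility with the $\hG$-integral structure. Iritani formulated this compatibility, proved it in toric cases, and proposed a Riemann--Hilbert approach to it (see \cite[Section 3]{Iri2}). Shen and Shoemaker proved it after restricting to exceptional curves \cite{SS}; see also \cite{MX}. We prove it for threefolds, together with the convergence needed to state it.

\subsection{Outline}
Section~\ref{sec:blocks} introduces elementary lattices and Stokes blocks. In Section~\ref{sec:blowup} we compute the blocks of a blow-up and prove Theorem~\ref{thm:structure}. Section~\ref{sec:quadric} proves Theorem~\ref{thm:quadric} and records its consequences over $\RR$. The last three rows of Table~\ref{tab:main} are treated in Section~\ref{sec:three}, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

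\subsection*{Notation}
Rationality descends to a finitely generated subfield, and our necessary conditions persist under field extension. When proving them we therefore assume that $k$ is finitely generated and $\kbar\subset\C$.

Every variety $V$ whose cohomology we use is smooth and projective, and is either geometrically rational of dimension at most $3$ or of dimension at most $1$. Hence $H(V):=H^{\mathrm{even}}(V_\C,\C)$ is spanned by algebraic classes and is isomorphic to $K(V)_\C$. The group $G$ acts on it $\C$-linearly through a finite quotient, preserving Gromov--Witten invariants. A decomposition $\langle A_1,\dots,A_n\rangle$ is semiorthogonal if $\chi(A_j,A_i)=0$ for $j>i$.

\section{Elementary lattices and Stokes blocks}\label{sec:blocks}

\subsection{Elementary lattices}

\begin{defn}\label{def:elem}
Let $Z$ be a connected smooth projective $k$-scheme and let $\alpha\in\Br Z$. Assume that either
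\begin{enumerate}
\item[(i)] $\dim Z=0$, or
\item[(ii)] $Z$ is a curve whose geometric components have positive genus, and $\alpha=0$.
\end{enumerate}
Suppose that a class in the $\alpha$-twisted Grothendieck group of $Z\times_kX$ induces a map $\Phi\colon K(Z)\to K(X)$ preserving $\chi$. We call the image of $\Phi$, and also its complexification, \emph{elementary}. Its \emph{genus} is $h^1(\OO_Z)$.
\end{defn}

An elementary lattice is unimodular and is a permutation $G$-module. Its genus is determined by its Euler form. In case (i) it has an orthonormal basis permuted by $G$, so it contains an invariant $v$ with $\chi(v,v)>0$. In case (ii) we have $\chi(v,v)\le0$ for all $v$. If moreover the rank is $2$, then $G$ acts trivially, and $\Phi(\OO_Z)$ is a primitive vector \emph{that comes from $K_0(X)$}. A semiorthogonal decomposition of $K(X)_\C$ into elementary subspaces is automatically one of $K(X)$, by unimodularity.

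\begin{lemma}\label{lem:mutation}
Let $\langle A_1,\dots,A_n\rangle$ and $\langle A_1',\dots,A_n'\rangle$ be semiorthogonal decompositions of $K(X)_\C$. Suppose that for some permutation $\sigma$ we have $A_1'+\dots+A_j'=A_{\sigma(1)}+\dots+A_{\sigma(j)}$ for all $j$. Then all $A_i$ are elementary if and only if all $A_i'$ are, and in that case the genera agree.
\end{lemma}

\begin{proof}
A semiorthogonal decomposition is determined by its flag of partial sums. Move $A_{\sigma(1)}$ to the front by mutating its predecessors through it. This changes them only modulo $A_{\sigma(1)}$. Repeating the process produces $\langle A_i'\rangle$.

Mutation through $\Phi(K(Z))$ is the operator $1-\Phi\Phi^*$, where $\Phi^*$ is a left or right adjoint. It is induced by a class in $K_0(X\times_kX)$, and it is an isometry on the subspace being mutated. So mutations, and their inverses, preserve elementary subspaces and genera.
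\end{proof}

\subsection{The quantum connection}

Write $\tau=\tau_0+\tau_2+\tau'\in H(X)$ with $\tau'\in H^{\ge4}$. The genus zero potential of a threefold $X$ is its classical cubic term plus
\begin{equation}\label{eq:potential}
\sum_{\beta\neq0}e^{\tau_2\cdot\beta}F_\beta(\tau').
\end{equation}
Here $F_\beta$ is a weighted homogeneous polynomial of degree $c_1\cdot\beta$, with weights $1$ on $H^4$ and $2$ on $H^6$. We call $X$ \emph{convergent} if the coefficients of $F_\beta$ are bounded by $C^{\omega\cdot\beta}$ for a constant $C$ and an ample class $\omega$, which we take to be $G$-invariant.

In that case let $B_X\subset H(X)$ be the open set on which \eqref{eq:potential} converges normally. It is stable under subtracting positive multiples of $\omega$, and a large multiple moves any compact set into it. Hence the fixed locus $B_X^G$ is connected. If $X$ is Fano, then $H^2(X)\subset B_X$.

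The quantum connection is
\[
\nabla_a=\partial_a+z^{-1}a\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}U+\mu,
\]
where $U$ is quantum multiplication by the Euler field and $\mu=(\deg-\dim X)/2$. Let $M(\tau,z)$ be the inverse of the standard fundamental solution, so that $M\cdot1=1+\tau/z+O(z^{-2})$ is the $J$-function. For $V\in K(X)_\C$ put
\[
s(V)=(2\pi)^{-\dim X/2}M^{-1}z^{-\mu}z^{c_1}\bigl(\hG_X\Ch V\bigr),\qquad \Ch=(2\pi i)^{\deg/2}\operatorname{ch}.
\]
This identifies $K(X)_\C$ equivariantly with the space of flat sections, and
\begin{equation}\label{eq:pairing}
\bigl(s(V)(e^{-\pi i}z),s(W)(z)\bigr)=\chi(V,W);
\end{equation}
see \cite{GGI}. Define the \emph{exponent}
\[
h_V(\phi)=\limsup_{\epsilon\to0^+}\epsilon\log\|s(V)(\epsilon e^{i\phi})\|.
\]
By Gronwall's inequality it is locally Lipschitz in $(\tau,\phi)$, uniformly in $V\neq0$.

Call $\theta\in\RR$ \emph{separating} if the numbers $\Rea(ue^{-i\theta})$ are distinct for distinct eigenvalues $u$ of $U$. The splitting theorem for systems of Poincar\'e rank one \cite[Chapters 3 and 8]{Bal} then gives a decomposition $K(X)_\C=\bigoplus_uA_u$ such that, for $V=\sum V_u$,
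\begin{equation}\label{eq:exponent}
h_V(\phi)=\max_{V_u\neq0}\bigl(-\Rea(ue^{-i\phi})\bigr)\qquad(\theta-\pi\le\phi\le\theta).
\end{equation}
We call the $A_u$ the \emph{Stokes blocks}. They are determined by the exponents at $\theta$ and $\theta-\pi$. By \eqref{eq:pairing} they are semiorthogonal when ordered by decreasing $\Rea(ue^{-i\theta})$. If $\tau$ is $G$-invariant, the connection splits into isotypic parts, so $A_u$ is isomorphic as a $G$-module to the generalized $u$-eigenspace of $U$.

\begin{lemma}\label{lem:continuity}
Fix a connection as above and a separating $\theta$. Suppose that a second connection, with the same space $K(X)_\C$ of solutions, has sufficiently close spectrum and exponents. Then for separating $\theta'$ near $\theta$, each block of the first connection is a sum of blocks of the second.
\end{lemma}

\begin{proof}
Let $V$ lie in a block of the second connection whose eigenvalue is near $u$. Its exponents for the first connection at $\theta$ and $\theta-\pi$ are near those of $e^{-u/z}$. By \eqref{eq:exponent}, $V\in A_u$.
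\end{proof}

Call $\tau\in B_X^G$ \emph{generic} if the number of distinct eigenvalues of $U$ is maximal on $B_X^G$. The generic points form a connected dense open set.

\begin{prop}\label{prop:independent}
If all blocks are elementary for one generic $\tau$ and one separating $\theta$, then this holds for all such pairs, with the same genera.
\end{prop}

\begin{proof}
By connectedness it suffices to compare the separating pairs $(\tau,\theta)$ near a given pair $(\tau_1,\theta_1)$, where $\tau_1$ is generic and $\theta_1$ is arbitrary. Choose $\theta_2\in(\theta_1,\theta_1+\pi)$ separating for $\tau_1$. By Lemma~\ref{lem:continuity}, the blocks for $(\tau,\theta_2)$ do not depend on $\tau$. By \eqref{eq:exponent}, the filtration of $K(X)_\C$ by $h_V(\theta)$ consists of partial sums of these blocks in some order. It is also the flag of the blocks for $(\tau,\theta)$. Apply Lemma~\ref{lem:mutation}.
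\end{proof}

\subsection{Degenerate limits}\label{sec:limits}

Let $D$ be a semiample divisor class such that $mD-K_X$ is ample for $m\gg0$. Let $\tau^\circ\in H^{\ge4}$, with $\tau^\circ=0$ unless $D$ is ample. Write the parameter as $D\log Q+\tau^\circ+t$ and expand in $x=(Q,t)$. At $x=0$ only curves of $D$-degree zero contribute.

We have $M=Q^{D/z}M(x)$ with $M(x)$ a power series in $x$. Define the \emph{normalized solution}
\[
N(x)=M(0)^{-1}M(x)=1+N_1z^{-1}+N_2z^{-2}+\cdots.
\]
Then $N_1\cdot1=t$, and the derivatives of $N_1$ in $t$ are the operators of quantum multiplication. Moreover
\begin{equation}\label{eq:s0}
s(V)=N(x)^{-1}Q^{-D/z}s_0(V),
\end{equation}
where $s_0(V)$ is flat for the connection at $x=0$. This defines blocks at $x=0$. The same notation applies in other dimensions.

Give matrix-valued power series in $x$ the $\ell^1$ norm on a small polydisc. For $a>0$ put
\[
\Bigl\|\sum_{j\ge0}f_jz^{-j}\Bigr\|_a=\sum_j\|f_j\|\,j!\,a^{-j}.
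\]

\begin{lemma}\label{lem:limit}\hfill
\begin{enumerate}
\item A threefold $X$ is convergent if and only if its quantum product converges near $x=0$. In that case the nearby points with $Q\neq0$ lie in $B_X$.
\item If the product converges near $x=0$, then for each $a>0$ the norms $\|N^{\pm1}-1\|_a$ tend to $0$ as the polydisc shrinks.
\item In that case each block at $x=0$ is a sum of blocks at any nearby $x$ with $Q\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $F_\beta\neq0$, then $\omega\cdot\beta$ is comparable to $n:=D\cdot\beta+c_1\cdot\beta$, and to $D\cdot\beta$ if $D$ is ample. So the bound on $F_\beta$ gives convergence. Conversely, extract the terms of given degree in $Q$ and, if $D$ is not ample, of given weight in $t'$. The result is a Laurent polynomial of degree $O(n)$ in $e^{t_2}$ and $t'$, bounded by $C^n$ on a fixed ball. Its coefficients are therefore bounded by $C_1^n$.

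(2) Let $\vartheta$ be the radial vector field in $x$, and let $P(x)=(D+t)\star$. Then $P(0)$ is cup product with $D$, and flatness gives
\begin{equation}\label{eq:radial}
\vartheta N_{j+1}=N_jP(x)-DN_j.
\end{equation}
Since $(\operatorname{ad}D)^7=0$, the series $N_j$ vanishes to order at least $j/7$ at $x=0$. In particular each Taylor coefficient of $N$ is a polynomial in $z^{-1}$. Equation \eqref{eq:radial} now gives $\|N_j\|\le C^j/j!$ on a fixed polydisc. Shrinking the radius by a factor $\epsilon$ improves this by $\epsilon^{j/7}$. The inverse is the adjoint of $N(-z)$.

(3) By (2) and \eqref{eq:s0}, the exponents at $x$ and at $0$ differ by at most $a$ when $x$ is small. Apply Lemma~\ref{lem:continuity}.
\end{proof}

\section{The Stokes blocks of a blow-up}\label{sec:blowup}

Let $X$ be a geometrically rational threefold. Let $\varphi\colon\tX\to X$ be the blow-up of a smooth connected $k$-subscheme $Z$ of codimension $r\in\{2,3\}$, with normal bundle $\mathcal N$. Write $j\colon E\to\tX$ for the exceptional divisor and $\pi\colon E\to Z$ for the projection. Consider the isometries
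\begin{equation}\label{eq:orlov}
\begin{aligned}
&W\mapsto j_*\pi^*(W\otimes\det\mathcal N^{-1})\otimes\OO(E)&&(r=2),\\
&W\mapsto j_*\pi^*W\otimes\OO(E),\quad W\mapsto j_*\pi^*W&&(r=3),
\end{aligned}
\end{equation}
from $K(Z)$ to $K(\tX)$. Together with $\varphi^*$ they give Orlov's decomposition.

\begin{prop}\label{prop:blowup}
The threefold $X$ is convergent if and only if $\tX$ is. In that case there is an open isomorphism $\tilde\tau\mapsto(\tau,(\varsigma_l)_l)$ from a nonempty open subset of $B_{\tX}^G$ into $B_X^G\times(H(Z)^G)^{r-1}$ with the following property. For separating $\theta$ near $3\pi/4$, the blocks of $\tX$ at $\tilde\tau$ are the images of the blocks of $X$ at $\tau$ under $\varphi^*$, and of the blocks of $Z$ at the $\varsigma_l$ under \eqref{eq:orlov}.
\end{prop}

We first deduce the following refinement of Theorem~\ref{thm:structure}.

\begin{thm}\label{thm:blocks}
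Let $X$ be a smooth projective threefold that is rational over $k$. Then $X$ is convergent. At any point of $B_X^G$, and at any degenerate limit with $D$ and $\tau^\circ$ invariant, each Stokes block is a semiorthogonal sum of elementary subspaces. Their genera, summed over all blocks, add up to $h^{1,2}(X)$.
\end{thm}

\begin{proof}
Call $X$ \emph{good} if it is convergent and its blocks at generic points are elementary, of total genus $h^{1,2}(X)$. By Lemmas~\ref{lem:continuity} and~\ref{lem:limit}, it suffices to show that $X$ is good.

The blocks of $\PP^n$ are mutations of $\OO,\dots,\OO(n)$ \cite{GGI}, so $\PP^3$ is good. The blocks of a center $Z$ at an invariant parameter are also elementary. Indeed, if the geometric components of $Z$ are points or curves of positive genus, the only block is $K(Z)$. If they are rational curves, there are two blocks, each spanned by the bundles $\OO(n)$ on all components for a single $n$. Such a bundle is a twisted line bundle for a Brauer class on $H^0(Z,\OO_Z)$, so these blocks are of type (i).

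In Proposition~\ref{prop:blowup} we may take both $\tilde\tau$ and $\tau$ generic. A subspace $A$ is elementary if and only if $\varphi^*A$ is, because $\varphi_*\varphi^*=1$. Also $h^{1,2}(\tX)=h^{1,2}(X)+h^1(\OO_Z)$. By Proposition~\ref{prop:independent}, $X$ is good if and only if $\tX$ is. We conclude by weak factorization over $k$ with projective intermediate varieties \cite{AKMW}.
\end{proof}

The rest of this section proves Proposition~\ref{prop:blowup}.

\subsection{The formal decomposition}

Put $\rho=c_1(\mathcal N)$. We use the parameters
\[
\varphi^*\omega\log Q-E\log q+t,\qquad \omega\log Q+\tau,\qquad \omega|_Z\log Q-\tfrac{\rho}{r-1}\log q+\varsigma_l
\]
on $\tX$, on $X$, and on $r-1$ copies of $Z$. Put $x=(Q,t)$. We use the following theorem of Iritani \cite[Theorem 5.18]{Iri1}, in the form recalled in \cite[Section 2]{Iri3}.

There are a formal change of variables $x\mapsto y=(Q,\tau-\tau^\circ,\varsigma_l-\varsigma_l^\circ)$ and a homogeneous isomorphism of quantum connections
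\[
\Psi\in\operatorname{Hom}\bigl(H(\tX),H(X)\oplus H(Z)^{r-1}\bigr)\otimes\C[q^{\pm1/4}][[x,z]].
\]
Here $\tau^\circ\in q^{-1}H^{\ge4}(X)[q^{-1}]$, and
\[
\varsigma^\circ=-q+\pi i\rho\quad(r=2),\qquad \varsigma_l^\circ=\pm2i\sqrt q\quad(r=3).
\]
The $X$-component of $\Psi_0:=\Psi|_{x=0}$ is $\varphi_*+O(q^{-1})$. For $r=2$, its $Z$-component is a nonzero constant times $\pi_*j^*+O(q^{-1})$.

Let $N$ be the normalized solution for $\tX$, and let $N'$ be the direct sum of those for $X$ and the copies of $Z$. The matrix $N'\Psi N^{-1}$ is annihilated by $\vartheta+z^{-1}\operatorname{ad}\omega$, so it is constant in $x$. Thus, as in \cite[Section 5.8]{Iri1},
\begin{equation}\label{eq:birkhoff}
N'\Psi=\Psi_0N.
\end{equation}
This is a Birkhoff factorization. It determines $\Psi$, $N'$, and hence $y$, order by order from $\Psi_0$ and $N$.

We need these statements when $Z_\C$ has several components $Z_i$. Blow them up one at a time, with a variable $q_i$ for each. The formulas for $\tau^\circ$ and $\Psi_0$ in \cite[Section 3]{Iri3} are local: apart from the term $\varphi_*$, they involve only restriction to $E_i$ and push-forward from $Z_i$. At $Q=0$, the quantum corrections are likewise sums of terms that factor through the $E_i$. Since the $E_i$ are disjoint, the local terms for one component commute with the quantum multiplication coming from the others. By uniqueness in \eqref{eq:birkhoff}, the composite decomposition therefore has initial values given by the same formulas, summed over the components.

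These initial values and the Taylor coefficients of $N$ are Laurent polynomials in the $q_i^{1/4}$. By \eqref{eq:birkhoff}, so are the coefficients of $\Psi$ and $y$. We may thus set every $q_i$ equal to $q$. Then $\Psi_0$ and $N$ are $G$-equivariant, so by \eqref{eq:birkhoff} the map $x\mapsto y$ is $G$-equivariant.

\subsection{Convergence}

Set $q=1$. The series $\Psi_0=\sum\psi_nz^n$ is a formal isomorphism between two convergent connections. The target is a sum of regular singular connections twisted by $e^{-u/z}$, where $u\in\{0,-1\}$ or $u\in\{0,\pm2i\}$. Hence $\Psi_0$ is $1$-summable in the direction $\pi/4$, which is not the argument of a difference of these numbers \cite{Bal}.

So on a closed sector $\Sigma$ slightly larger than $-\pi/4\le\arg z\le3\pi/4$, there is an isomorphism of connections $\Psi_0^+$ with
\begin{equation}\label{eq:gevrey}
\Bigl\|\Psi_0^+-\sum_{m<n}\psi_mz^m\Bigr\|\le C\,n!\,R^{-n}|z|^n\qquad(n\ge0)
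\end{equation}
for some $C,R>0$ and small $z\in\Sigma$. The same holds for the inverse. Fix $a<R/3$.

For $g=\sum_{n\ge0}g_nz^n$ put $|g|_b=\sum\|g_n\|b^n/n!$. Let $[\,\cdot\,]_-$ and $[\,\cdot\,]_+$ denote the parts of negative and nonnegative degree in $z$. If $f$ is a series in $z^{-1}$, the binomial theorem gives, for either order of the factors,
\[
\|[fg]_-\|_a\le\|f\|_a|g|_a,\qquad |[fg]_+|_b\le\|f\|_a|g|_{a+b}.
\]
From \eqref{eq:birkhoff} we obtain
\[
\Psi=\bigl[N'^{-1}[\Psi_0N]_+\bigr]_+,\qquad N-1=\bigl[\Psi_0^{-1}[(N'-1)\Psi]_-\bigr]_-.
\]
Therefore
\begin{equation}\label{eq:contraction}
\|N-1\|_a\le|\Psi_0^{-1}|_a\,|\Psi_0|_{3a}\,\|N'-1\|_a\,\|N'^{-1}\|_a\,\|N\|_a.
\end{equation}

Suppose that $X$ is convergent, and expand in $y$. By Lemma~\ref{lem:limit}, the coefficient of $\|N\|_a$ in \eqref{eq:contraction} is less than $1/2$ on a small polydisc. Apply \eqref{eq:contraction} to the truncations of $N$ in $y$, which have finite norm. We find $\|N-1\|_a\le1$. Thus $N_1$ converges, and so does $t=N_1\cdot1$. The change of variables is then analytic, and the quantum product of $\tX$ converges near $x=0$. By Lemma~\ref{lem:limit}, $\tX$ is convergent. The converse follows in the same way from $N\Psi^{-1}=\Psi_0^{-1}N'$.

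Now suppose that both are convergent, and take $x$ small. We claim that
\[
\Psi^+:=N'^{-1}\Psi_0^+N
\]
is bounded as $z\to0$ in $\Sigma$. Write $N'^{-1}=\sum L_mz^{-m}$. In the term $L_m\Psi_0^+N_nz^{-m-n}$, use \eqref{eq:gevrey} to order $m+n$. The polar parts converge absolutely, and their sum is $[N'^{-1}\Psi_0N]_-=0$. The remainders are bounded by a constant times
\[
\sum_{m,n}\frac{(m+n)!}{m!\,n!}\Bigl(\frac aR\Bigr)^{m+n}<\infty.
\]
This proves the claim, and the inverse of $\Psi^+$ is bounded for the same reason.

Write $s'$ and $s_0'$ for the flat sections on $X$ and the copies of $Z$. Define
\[
\Theta\colon K(\tX)_\C\to K(X)_\C\oplus K(Z)_\C^{r-1}\qquad\text{by}\qquad\Psi_0^+s_0(V)=s_0'(\Theta V).
\]
By \eqref{eq:s0} we have $\Psi^+s(V)=s'(\Theta V)$. So $\Theta$ preserves exponents on $\Sigma$, and hence matches the blocks. Fix a small $Q\neq0$ and restrict $x\mapsto y$ to the $G$-fixed loci. It remains to show that $\Theta^{-1}$ is given by $\varphi^*$ and \eqref{eq:orlov}, up to a scalar on each copy of $K(Z)$.

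\subsection{Identification with Orlov's decomposition}

This computation takes place at $x=0$, and is the three-dimensional case of the one in \cite{SS}. We include it because we need the precise twist. It is local along $Z$, so we assume that $Z_\C$ is connected. By homogeneity $\Theta$ does not depend on $q>0$.

Let $\delta_i$ be the Chern roots of $\mathcal N$. At $x=0$ the operator $M$ is $H(X)$-linear, and the $J$-function is \cite{SS}
\[
q^{-E/z}\sum_{d\ge0}q^d\,\frac{\prod_{c=0}^{d-1}(E-cz)}{\prod_i\prod_{c=1}^d(\delta_i-E+cz)}.
\]
We also have $\hG_{\tX}=\hG_X\,\Gamma(1+E)\prod_i\Gamma(1+\delta_i-E)/\Gamma(1+\delta_i)$. For $\alpha\in H(X)$ put $\gamma=(2\pi)^{-3/2}z^{c_1(X)}z^\mu\alpha$, and put $w=q/z^{r-1}$. Since $M^{-1}$ is adjoint to $M(-z)$,
\[
(\varphi^*\alpha,s_0(V))=\int_{\tX}\gamma\,\hG_X\Ch V\sum_{d\ge0}w^{E+d}E\,\Gamma(E+d)\prod_i\frac{(\delta_i-E)\Gamma(\delta_i-E-d)}{\Gamma(1+\delta_i)}.
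\]
For a power series $f$, the class $\varphi_*f(E)-f(0)$ is the push-forward from $Z$ of the total residue of $-f(-s)/\bigl(s\prod_i(s+\delta_i)\bigr)$. So the $d$-th term is a residue near $s=-d$. Summing the residues gives
\begin{equation}\label{eq:MB1}
(\varphi^*\alpha,s_0(\varphi^*V))=\int_X\gamma\hG_X\Ch V+\int_Z\gamma\hG_Z\Ch V\int w^{-s}\Gamma(-s)\prod_i\Gamma(s+\delta_i)\frac{ds}{2\pi i},
\end{equation}
with contour $\Rea s=1/2$. For $V=j_*\pi^*W\otimes\OO(mE)$, the integrand acquires the factor $e^{-2\pi ims}(1-e^{2\pi is})$. With $v=e^{(2m-1)\pi i}w$ we get, by continuation from $v>0$,
\begin{equation}\label{eq:MB2}
(\varphi^*\alpha,s_0(V))=\int_Z\gamma\hG_Z\Ch W\int v^{-s}\,\frac{\prod_i\Gamma(s+\delta_i)}{\Gamma(1+s)}\,ds.
\end{equation}
The remaining components of these flat sections are obtained by applying $zq\partial_q$, which acts as $E\star$.

The contour integral in \eqref{eq:MB1} is $O(|w|^{-1/2})$ for $|\arg w|<(r+1)\pi/2$, a range that covers $\Sigma$. So $s_0(\varphi^*V)$ lies in the block with eigenvalue $0$. Now let $q\to\infty$ with $z$ fixed. Then $\tau^\circ\to0$, the $X$-component of $\Psi_0^+$ tends to $\varphi_*$, and only the first term of \eqref{eq:MB1} survives. Hence $\Theta(\varphi^*V)=V$.

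If $r=3$, the contour integral in \eqref{eq:MB2} is $4\pi i\int_v^\infty K_0(2\sqrt\xi)\,d\xi/\xi$. For $m\in\{0,1\}$ it grows like $e^{-2\sqrt v}$ on $\Sigma$, up to powers. So $\OO_E(E)$ and $\OO_E$ span the blocks with eigenvalues $2i\sqrt q$ and $-2i\sqrt q$.

If $r=2$, take $m=1$. On a curve, $\prod_i\Gamma(s+\delta_i)=\Gamma(s)\Gamma(s+\rho)$. The contour integral is therefore
\[
2\pi i\int_v^\infty\xi^{\rho-1}e^{-\xi}\,d\xi\sim2\pi i\,v^{\rho-1}e^{-v}\qquad\text{on }\Sigma.
\]
So $V$ lies in the block with eigenvalue $-q$. Applying $zq\partial_q$ to \eqref{eq:MB2} gives, up to a constant factor,
\[
\pi_*j^*s_0(V)=e^{q/z}z^{-\mu}z^{c_1(Z)}q^\rho e^{\pi i\rho}\,\hG_Z\Ch W.
\]
On the other hand, since $\varsigma^\circ=-q+\pi i\rho$, we have up to a constant factor
\[
s_0'(W')=e^{q/z}z^{-\mu}z^{c_1(Z)}q^\rho e^{-\pi i\rho}\,\hG_Z\Ch W'.
\]
Letting $q\to\infty$ shows that $\Theta V$ is a fixed multiple of $W\otimes\det\mathcal N$. This completes the proof of Proposition~\ref{prop:blowup}.\qed

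\section{Quadric bundles and obstructions to sections}\label{sec:quadric}

Let $\pi\colon Y\to\PP^1$ be a flat family of $n$-dimensional quadrics in a projective bundle, where $n\in\{1,2\}$. Assume that $Y$ is smooth and that some fiber is singular. The singular fibers then have corank one. Let $H$ be the relative hyperplane class and $F$ the class of a fiber.

For $n=2$, let $\Gamma\to\PP^1$ be the double cover parametrizing the rulings, and let $g$ be its genus. There are $2g+2$ singular fibers. Let $P\in K(Y)$ be the class of $\OO(1,0)$ on a smooth geometric fiber, and put
\[
\mathcal K=\{v\in K(Y):\chi(v,\OO)=\chi(v,\OO(F))=\chi(\OO(H),v)=\chi(\OO(H+F),v)=0\}.
\]
By Kuznetsov's description of $D^b(Y_\C)$ \cite[Theorem 4.2]{Kuz1}, together with Tsen's theorem, $\mathcal K$ is isometric to $K(\Gamma)$, with $\pm P$ corresponding to a point. In particular,
\begin{equation}\label{eq:Kform}
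\chi(v,v)=(1-g)\,\chi(v,P)^2\qquad(v\in\mathcal K).
\end{equation}

\begin{prop}\label{prop:quadric}
Let $n=2$ and $g\ge1$. If $Y$ is rational over $k$, then $\mathcal K$ is elementary of genus $g$. It therefore contains a primitive vector $v$ that comes from $K_0(Y)$ and satisfies $\chi(v,v)=1-g$.
\end{prop}

\begin{lemma}\label{lem:odd}
Let $n=2$. If $\chi(v,P)$ is odd for some $v\in K_0(Y)$, then $\pi$ has a section.
\end{lemma}

\begin{proof}
The generic fiber of $\pi$ is the Weil restriction of a conic $C$ over $k(\Gamma)$. Over $k(\Gamma)$ it carries a form $\mathcal S$ of $\OO(1,0)^{\oplus2}$, whose endomorphism algebra is the quaternion algebra of $C$. If $C$ has no point, this is a division algebra, so every group $\operatorname{Ext}^i(-,\mathcal S)$ has dimension divisible by $4$. But $\chi(v,\mathcal S)=2\chi(v,P)$. So $C$ has a point, and hence so does the generic fiber.
\end{proof}

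\begin{proof}[Proof of Theorem~\ref{thm:quadric}]
A section makes the generic fiber rational. Conversely, let $Y$ be rational with $g\ge2$. By \eqref{eq:Kform}, the class $v$ of Proposition~\ref{prop:quadric} has $\chi(v,P)=\pm1$. Apply Lemma~\ref{lem:odd}.
\end{proof}

Before proving the proposition, we record what this gives over $\RR$.

\begin{cor}
A smooth real double cover $Y$ of $\PP^1\times\PP^2$ branched in a $(2,2)$-divisor is rational if and only if $Y(\RR)\to\PP^1(\RR)$ is surjective. In particular, the one-oval threefold of \cite[Example 1.6]{FJSVV1} is irrational. So is the threefold $x^2+y^2+z^2=u\,p(u)$ of \cite{CTP,BP}, for every positive separable $p\in\RR[u]$ of degree at least $4$.
\end{cor}

\begin{proof}
A real quadric surface bundle over $\PP^1$ has a section exactly when it is surjective on real points \cite[Satz 22]{Wit}. The last threefold has a smooth quadric bundle model with $\deg p+2$ singular fibers, and it has no real points over $u<0$.
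\end{proof}

\subsection{Proof of Proposition~\ref{prop:quadric}}

Take the degenerate limit with $D=F$. The subspace $H_{\mathrm{amb}}\subset H(Y)$ generated by $H$ and $F$ is a direct summand of the connection. It is all of $H(Y)$ when $n=2$.

\begin{lemma}\label{lem:fiber}
At this limit, the eigenvalues on $H_{\mathrm{amb}}$ are $4,0,-4$ if $n=2$, and $2,-2$ if $n=1$. Each has multiplicity two. For $\theta=0$, the first block of $H_{\mathrm{amb}}$ is spanned by $\OO$ and $\OO(F)$. If $n=2$, the last is spanned by $\OO(H)$ and $\OO(H+F)$.
\end{lemma}

\begin{proof}
On the subspace $F\cdot H_{\mathrm{amb}}$ and on the quotient, the operator $U$ has the spectrum of a smooth fiber, restricted to powers of the hyperplane class. This gives the eigenvalues.

Write $Y_\C\in|2H+aF|$ inside the bundle of lines in $\bigoplus_{i=1}^{n+2}\OO(a_i)$, and write $c_1=nH+mF$. Take the parameter $H\log q$. The fiberwise mirror theorem \cite{Giv} gives
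\[
J=e^{-\kappa q/z}q^{H/z}\sum_{d\ge0}q^d\,\frac{\prod_{c=1}^{2d}(2H+aF+cz)}{\prod_i\prod_{c=1}^d(H+a_iF+cz)},
\]
where $\kappa=0$ if $n=2$, and $\kappa=2$ if $n=1$. Put $w=q/z^n$ and let $\alpha\in\{1,F\}$. Summing residues as in \eqref{eq:MB1}, we find that up to a constant
\[
(\alpha,s_0(\OO))=e^{\kappa q/z}\int_{\PP^1}z^{mF}(z^\mu\alpha)\,\hG_{\PP^1}\int_{\Rea s=1}w^{-s}\,\frac{\prod_i\Gamma(s+a_iF)}{\Gamma(2s+aF)}\,ds.
\]
For $w>0$, move the contour to $\Rea s=(4w)^{1/n}$. By Stirling's formula, the inner integral and its derivatives are $O\bigl(w^Ce^{-n(4w)^{1/n}}\bigr)$. Derivatives in $q$ give the remaining components. So at $q=1$ the exponent $h_\OO(0)$ is at most $-4$ if $n=2$, and at most $-2$ if $n=1$. Thus $\OO$ lies in the first block.

Tensoring by $\OO(F)$ multiplies the integrand by $e^{2\pi iF}$, so $\OO(F)$ lies there too. Tensoring by $\OO(H)$ replaces $w$ by $e^{-2\pi i}w$. For $n=2$ this gives the same decay along $\arg z=-\pi$, which characterizes the last block.
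\end{proof}

For $n=2$, semiorthogonality now shows that the middle block is $\mathcal K_\C$. If $Y$ is rational, then $\mathcal K$ is a sum of elementary lattices by Theorem~\ref{thm:blocks}. By \eqref{eq:Kform}, none of them has type (i). Since $\mathcal K$ has rank two, it is a single lattice of type (ii), and \eqref{eq:Kform} shows that its genus is $g$.\qed

\section{Families 4-1 and 4-2, and products}\label{sec:three}

\begin{prop}\label{prop:41}
Let $X$ belong to family 4-1. If $G$ fixes none of the four factors, then $X$ is irrational.
\end{prop}

\begin{proof}
A subgroup of $S_4$ with no fixed point contains a double transposition. After a finite extension we may thus assume that $G$ acts through $(12)(34)$. Then $H(X)$ has dimension $10$ and $H(X)^G$ has dimension $6$.

Let $h_1,\dots,h_4$ be the hyperplane classes, and take the parameter $\sum h_i\log q_i$. Put $p_i=h_i+q_i$ and $p=\sum p_i$, so that $U=p\star{}-\sum q_i$. The mirror theorem \cite{Giv} gives the relations $p_i\star p_i=q_ip$. Since the $h_i$ generate $H(X)$, the quantum algebra is a quotient of the $16$-dimensional algebra
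\[
\C[p_1,\dots,p_4]/(p_i^2-q_ip).
\]
For general $q$, this algebra has a component of length $8$ at the origin, and eight reduced points
\[
p_i=\epsilon_i\sqrt{q_i}\,\sigma,\qquad p=\sigma^2,\qquad\text{where }\sigma=\sum\epsilon_i\sqrt{q_i},\quad\epsilon_i=\pm1.
\]
The eight points are conjugate over $\C(q_1,\dots,q_4)$. Since $10>8$, all of them occur in the quantum algebra, and the origin occurs with length $2$.

Specialize to the invariant parameter $q=(a^2,a^2,b^2,b^2)$, with $a,b$ general. The eigenvalues $4(a\pm b)^2$ of $p$ are simple. The eigenvalues $4a^2$ and $4b^2$ each come from two distinct points that $G$ exchanges. So these four blocks each have a one-dimensional space of invariants. The remaining block, with $p=0$, has dimension $4$ and a two-dimensional space of invariants.

Suppose that $X$ is rational. Since $h^{1,2}(X)=1$, Theorem~\ref{thm:blocks} provides an elementary lattice of genus one. It has rank two and trivial $G$-action, so it lies in the block $p=0$. The other elementary summands of that block then have total rank two and no invariants. This is impossible for permutation modules.
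\end{proof}

The next observation is used for families 4-2, 3-3 and 3-9.

\begin{lemma}\label{lem:norm}
Let $S$ be $\PP^2$ or a smooth quadric surface with a $k$-point. Let $X\to S$ be a conic bundle whose discriminant is a smooth curve $\{f=0\}$, where $f$ is a form of even degree. Suppose that the residue along this curve is a constant $a\in k^\times$, and that $k(\sqrt a)$ splits the generic fiber. Then $X$ is birational over $S$ to $x^2-ay^2=cf$ for some $c\in k^\times$.
\end{lemma}

\begin{proof}
The class of the generic fiber differs from $(a,f)$ by an element of $\Br S=\Br k$. This element is split by $k(\sqrt a)$, so it equals $(a,c)$ for some $c$.
\end{proof}

\begin{prop}\label{prop:42}
Theorem~\ref{thm:main} holds for family 4-2.
\end{prop}

\begin{proof}
Assume that $X(k)\neq\emptyset$. Then $X$ is a conic bundle over a quadric $S\subset\PP^3$ with a $k$-point, and its discriminant $\Delta$ is a smooth curve of type $(2,2)$. The two negative sections meet different components of each singular fiber. They are defined over $k(\sqrt a)$ for some $a$, which is also the residue along $\Delta$. If $a$ is a square, then $X$ is birational to $S\times\PP^1$ and is rational. So assume that $a$ is not a square.

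\textbf{Case 1}: \emph{$G$ exchanges the rulings of $S$.} After an extension of degree at most two, we may assume that $a$ is also the discriminant of $S$, and still a nonsquare. Let $f_t$ be the pencil of quadrics through $\Delta$. Over the function field $k'$ of the genus one curve $y^2=a\det(f_t)$, the pencil contains a smooth quadric $S'\neq S$ of discriminant $a$.

Let $X'\subset S\times S'^\vee$ parametrize pairs consisting of a point of $S$ and a tangent plane of $S'$ through it. Since $S$ and $S'$ meet transversally, $X'$ is a smooth member of family 4-1. The Galois group acts on its factors by a double transposition. The conic bundle $X'\to S$ has residue $a$ along $\Delta$ and no other ramification. So its generic fiber differs from that of $X$ by a constant Brauer class.

Pass to the function field of a Severi--Brauer variety for this class. Then $X$ and $X'$ become birational. Both function field extensions are regular, so $a$ remains a nonsquare. By Proposition~\ref{prop:41}, $X$ is irrational.

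\textbf{Case 2}: $S=\PP^1\times\PP^1$. Contracting the two sections along either ruling gives morphisms $X\to Y_1$ and $X\to Y_2$. Here $Y_i\to\PP^1$ is a smooth quadric surface bundle with four singular fibers, so $g=1$. If either bundle has a section, then $X$ is rational.

Conversely, suppose that $X$ is rational. Let $P_i$ be the class $P$ on $Y_i$, pulled back to $X$. These are line bundles on two surfaces that meet transversally in a conic, and both have degree one on that conic. Hence $\chi(P_1,P_2)=-1$.

Apply Proposition~\ref{prop:quadric} to $Y_1$ to obtain a primitive $v\in\mathcal K$ defined over $k$. If $\chi(v,P_1)$ is odd, then $Y_1\to\PP^1$ has a section by Lemma~\ref{lem:odd}. Otherwise $v$ corresponds to a class of even rank and odd degree in $K(\Gamma)$, so $v\equiv P_1\pmod2$. Then $\chi(v,P_2)$ is odd. By adjunction there is a class in $K_0(Y_2)$ with the same pairing, so $Y_2\to\PP^1$ has a section.
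\end{proof}

\begin{prop}\label{prop:product}
Let $S$ be a del Pezzo surface over $k$. If $\PP^1\times S$ is rational, then so is $S$.
\end{prop}

\begin{proof}
Suppose that $\PP^1\times S$ is rational and $S$ is not. Then $S(k)\neq\emptyset$. By \cite{Isk} we may assume that $S$ is minimal of degree $d\le4$. So either $S$ has Picard rank one, or it has Picard rank two and is a conic bundle over $\PP^1$.

At parameters in $H^2$, the flat sections of $\PP^1\times S$ are tensor products of flat sections of the factors. For a general parameter on $\PP^1$, each block of $S$ at an invariant parameter in $H^2(S)$ is therefore equivariantly isometric to a block of $\PP^1\times S$. Since $h^{1,2}(\PP^1\times S)=0$, Theorem~\ref{thm:blocks} shows that every such block contains an invariant vector $v$ with $\chi(v,v)>0$.

In Picard rank one, take the parameter $0$ and $\theta$ near $0$. The first block is spanned by $\OO$, by Gamma conjecture I for del Pezzo surfaces \cite{HKLY}. A later block gives such a $v$ with $\chi(v,\OO)=0$. In the conic bundle case we have $H(S)^G=H_{\mathrm{amb}}$. By Lemmas~\ref{lem:fiber} and~\ref{lem:limit}(3), there is such a $v$ with $\chi(v,\OO)=\chi(v,\OO(F))=0$.

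Write $\operatorname{ch}(v^\vee)=(m,c,e)$. The equation $\chi(\OO,v^\vee)=0$ reads $e=c\cdot K_S/2-m$. Hence
\[
\chi(v,v)=m^2+2me-c^2=-m^2+m\,c\cdot K_S-c^2.
\]
In Picard rank one, $c=bK_S$ with $b$ rational. Then $\chi(v,v)=-(m^2-dmb+db^2)\le0$, because $d\le4$. In the conic bundle case, the second equation gives $c\cdot F=-m$. So $c=\frac m2K_S+bF$, and $\chi(v,v)=m^2(d/4-1)\le0$. Both cases are contradictory.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A rational $X$ has a $k$-point, so assume that $X(k)\neq\emptyset$. Geometric Picard rank one is \cite[Theorem 1.1]{KP1}.

In higher rank we use the classification \cite{MM} and the lists of extremal rays in \cite{Mat}; see also \cite{Sha}. The group $G$ permutes the extremal rays and preserves their types, and the contraction of a $G$-stable face is defined over $k$. By these lists, among the 88 families $G$ can act nontrivially on the Picard group only in the following:
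\begin{center}
2-12, 21, 32;\quad 3-3, 7, 9, 10, 13, 17, 19, 20, 25, 27, 31;\\
4-1, 2, 3, 4, 6, 7, 8, 10, 12, 13;\quad all families of rank at least $5$.
\end{center}

\subsection{Families with no further condition}
Each family in Table~\ref{tab:models} has a birational contraction to the listed model whose face is preserved by all these symmetries. For the last row, the $\PP^1$-bundle structure is preserved as well.

\begin{table}[h]
\small
\begin{tabular}{p{4.7cm}p{10.6cm}}
Model & Families\\ \hline
$\PP^3$ & 2-4, 9, 15, 17, 19, 22, 25, 27, 28, 30, 33, 35;\newline 3-6, 11, 12, 14, 16, 18, 23, 25, 26, 29, 30;\quad 4-6, 9, 12;\quad 5-2\\
quadric & 2-7, 13, 23, 29, 31;\quad 3-10, 15, 19, 20;\quad 4-4;\quad 5-1\\
quintic del Pezzo threefold & 2-14, 20, 26\\
flag variety & 2-32;\quad 3-7, 24;\quad 4-7\\
$(\PP^1)^3$ & 3-27;\quad 4-3, 8, 13\\
$\PP^1$-bundle over $\PP^2$ or $\PP^1\times\PP^1$ & 2-24, 34, 36;\quad 3-5, 8, 17, 21, 22, 28, 31;\quad 4-5, 11\\ \hline
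\end{tabular}
\medskip
\caption{}\label{tab:models}
\end{table}

A form of any of these models is rational once it has a point. For the first five this is contained in \cite{KP1,KP2}. A form of the last is a smooth conic bundle over a rational surface. Its Brauer class is constant, and vanishes because there is a point.

A member of 2-21 or 3-13 either contracts over $k$ to a form of the quadric or the flag variety, or has Picard rank one. In the second case it is rational by \cite[Theorem 1.2]{KP2}.

\subsection{The remaining families}
The members of 2-10 and 2-16 are blow-ups over $k$ of members of 1-14, so they satisfy the same criterion.

If $G$ acts trivially on the Picard group of a member of 2-12, 3-3 or 3-9, then it contracts over $k$ to a model from Table~\ref{tab:models} and is rational. Suppose that the action is nontrivial. For 2-12, irrationality is \cite[Theorem 1.2]{KP2}. For 3-3 and 3-9, $X$ is a conic bundle over $\PP^2$. Over the quadratic extension $k(\sqrt a)$ that trivializes the action, it is the blow-up of a $\PP^1$-bundle along a curve mapping isomorphically to a smooth plane quartic. The Galois involution exchanges the components of the singular fibers. By Lemma~\ref{lem:norm}, $X$ is birational to $x^2-ay^2=f$, with $f$ a smooth quartic and $a$ a nonsquare. This is irrational by \cite[Proposition 3.4]{BW1}.

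A member of 2-18 is a smooth quadric surface bundle over $\PP^1$ with six singular fibers. A member of 3-4 is the blow-up of one of these along a conic. A member of 3-2 is the blow-up, along a bisection, of a smooth quadric surface bundle with eight singular fibers. In each case $G$ acts trivially on the Picard group and there is a $k$-point, so the quadric bundle is defined over $k$. Theorem~\ref{thm:quadric} applies.

If $G$ fixes a factor for a member of 4-1, then projection to the other three factors is birational onto a form of $(\PP^1)^3$, so $X$ is rational. Otherwise Proposition~\ref{prop:41} applies. Family 4-2 is Proposition~\ref{prop:42}.

Finally, a member of 4-10, 5-3 or 6-1, \dots, 10-1 with a $k$-point is $\PP^1\times S$ for a del Pezzo surface $S$ over $k$. If $K_S^2\ge5$, then $S$ is rational because it has a point. If $K_S^2\le4$, Proposition~\ref{prop:product} gives the criterion. This exhausts the 88 families.\qed

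\end{document}
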